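# Power laws for critical Poisson Boolean percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Poisson Boolean percolation on $\mathbb R^d$, $d\ge2$, at its critical intensity. We prove a quantitative bound on the one-arm probability for every radius distribution with a finite $d$-moment. It implies that the critical one-arm probability decays polynomially if and only if the radii have a finite moment of some order larger than $d$. For the power-law distributions $r^{-d-1-\delta}dr$ with $\delta$ small, we then determine critical exponents in every dimension. The two-point function is equivalent to an explicit multiple of $\|x\|^{-\delta}$, the one-arm exponent is $\delta+O(\delta^2)$, and the volume exponent, if it exists, equals $\delta/d$. The main tool is a gluing inequality whose constant does not depend on the number of clusters that a single ball can merge.

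## 1. Introduction

**Overview.** In Boolean percolation, balls with random radii are centered at the points of a Poisson process of intensity $\lambda$. Their union has an unbounded component when $\lambda$ exceeds a critical value $\lambda_c$. When the radii have fat tails, a long connection can be made by one large ball or by a chain of many smaller ones. A basic question is which of the two mechanisms prevails.

Gouéré [G] proved that for small $\lambda$ the moments of the cluster are dictated by the large balls. Gouéré and Théret [GT] extended this to the whole regime in which annuli are unlikely to be crossed. Duminil-Copin, Raoufi and Tassion [DRT] showed that this regime is the entire subcritical phase when the radii have a finite $5d-3$ moment. Dembin and Tassion [DT] obtained the same conclusion for all but countably many power laws.

These arguments need to vary the parameters, so they do not reach $\lambda_c$. In the plane, the critical model was described by Ahlberg, Tassion and Teixeira [ATT] using Russo–Seymour–Welsh theory. For $d\ge3$ and fat tails, we know of no earlier upper bound on critical connection probabilities. In this paper we prove such bounds. We also show that, when the tails are fat enough, a single ball still governs the two-point function at $\lambda_c$.

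**Definition of the model.** Let $d\ge2$. Write $\mathrm B_r^x$ for the closed Euclidean ball of radius $r$ centered at $x$, set $\mathrm B_r=\mathrm B_r^0$, and write $|\cdot|$ for the volume. Let $\mu$ be a finite nonzero measure on $(0,\infty)$ with
$$\int t^d\,d\mu(t)<\infty. \tag{1.1}$$
Let $\eta$ be a Poisson process of intensity $\lambda\,dz\otimes\mu$, with law $\mathbb P_{\lambda,\mu}$. We identify $(z,r)$ with $\mathrm B_r^z$. The *mass* of a set of balls is its measure under $\lambda\,dz\otimes\mu$.

A *chain* is a finite sequence of balls in which consecutive balls intersect. We write $K\leftrightarrow K'$ if some chain of balls of $\eta$ starts with a ball meeting $K$ and ends with a ball meeting $K'$. Let $\mathscr C$ be the component of the origin in the union of the balls. Set
$$\theta_\mu(\lambda)=\lim_{n\to\infty}\mathbb P_{\lambda,\mu}(0\leftrightarrow\partial \mathrm B_n),\qquad \lambda_c=\lambda_c(\mu)=\sup\{\lambda:\theta_\mu(\lambda)=0\}.$$
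By [G], we have $0<\lambda_c<\infty$. We use the Mecke formula and the Harris–FKG inequality for Poisson processes, for which we refer to [LP].

**Power laws at criticality.** Our first result holds under the minimal assumption (1.1), with constants that do not depend on $\mu$.

**Theorem 1.1.** *There exists $\alpha=\alpha(d)\in(0,1/4]$ such that the following holds for every $\mu$ satisfying (1.1). Let $r,w>0$ be such that $\lambda_c\, r^{d-1}w\,\mu([2r,w])>1$. Then for every $n\ge w$,*
$$\mathbb P_{\lambda_c,\mu}(\mathrm B_r\leftrightarrow\partial \mathrm B_n)\le 2\Big(\frac wn\Big)^{\alpha}+\lambda_c|\mathrm B_1|\Big(\frac{2n}{w}\Big)^{d}\int_w^\infty t^d\,d\mu(t).$$

**Corollary 1.2.** *For every $\mu$ satisfying (1.1), we have $\theta_\mu(\lambda_c)=0$. Moreover, the following are equivalent:*

1. *$\int t^{d+\delta}d\mu(t)<\infty$ for some $\delta>0$;*
2. *$\mathbb P_{\lambda_c,\mu}(0\leftrightarrow\partial \mathrm B_n)\le Cn^{-c}$ for some $c,C>0$ and all $n\ge1$.*

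*When they hold, there exist $c',C'>0$ such that $\theta_\mu(\lambda)\le C'(\lambda-\lambda_c)^{c'}$ for all $\lambda\ge\lambda_c$.*

**Critical exponents.** We now consider the family studied in [DT],
$$\mu_\delta=t^{-d-1-\delta}\mathbf 1_{t\ge1}\,dt,\qquad\delta>0.$$
In the next two theorems, $\delta_0>0$ is a constant depending only on $d$, and $\lambda_c=\lambda_c(\mu_\delta)$.

**Theorem 1.3 (Two-point function and one-arm probability).** *Let $0<\delta\le\delta_0$. As $\|x\|\to\infty$,*
$$\mathbb P_{\lambda_c,\mu_\delta}(0\leftrightarrow x)\sim\frac{\lambda_c\,c_{d,\delta}}{\|x\|^{\delta}},\qquad\text{where }\ c_{d,\delta}=\int_{1/2}^\infty\frac{|\mathrm B_t\cap \mathrm B_t^{e_1}|}{t^{d+1+\delta}}\,dt.$$
*Moreover, there exists $C$ such that for all $n\ge1$,*
$$C^{-1}n^{-\delta}\le\mathbb P_{\lambda_c,\mu_\delta}(0\leftrightarrow\partial \mathrm B_n)\le Cn^{-\delta/(1+3\delta)}.$$

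**Theorem 1.4 (Volume).** *Let $0<\delta\le\delta_0$. There exist $c=c(d)>0$ and $C=C(d,\delta)$ such that, for every large $N$, at least a proportion $c$ of the powers of two $R\in[N^{1-20\delta},N]$ satisfy*
$$C^{-1}R^{-\delta}\le\mathbb P_{\lambda_c,\mu_\delta}(|\mathscr C|\ge|\mathrm B_R|)\le CR^{-\delta}.$$
*The lower bound holds for all $R\ge1$. In particular,*
$$\limsup_{v\to\infty}\frac{-\log\mathbb P_{\lambda_c,\mu_\delta}(|\mathscr C|\ge v)}{\log v}=\frac\delta d.$$

**Remark 1.5.** The equivalent in Theorem 1.3 is that of the probability that one ball covers both points. The critical two-point function is therefore much larger than the square of the one-arm probability, in every dimension.

**Remark 1.6.** The constants $\alpha$ and $\delta_0$ given by the proof are very small. We do not prove that the one-arm and volume exponents exist. We also do not address the countable exceptional set in the sharpness theorem of [DT].

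**Key steps and inputs for the proof of Theorem 1.1.** We rely on ideas from recent work on Bernoulli percolation. Kozma and Nitzan [KN] reduced $\theta(p_c)=0$ to a gluing inequality, which has since been proved, also for hyperedges [Le, O, BR]. That inequality compares a cluster with a single vertex. Feng [F] and Demin [De] compared it with a whole deterministic path, and deduced polynomial decay of the critical one-arm probability on $\mathbb Z^d$.

Our three steps follow the plan of [F]. The difficulty is to make them uniform in the radius distribution. This uniformity lets us apply Theorem 1.1 with $r$ large, which is what gives the exponents. We remove the balls of radius larger than $w$ and assume that the one-arm probability decays too slowly.

- **Step 1: a flat scale.** At some scale the one-arm probability is almost constant. At this scale, every large deterministic connected set reaches a prescribed target with high probability. The flat scale and the second moment argument are adapted from [F]. Here the arms start from balls of the process that happen to fall on the set.
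- **Step 2: gluing.** We transfer this estimate from deterministic sets to the cluster of a ball. The inequality in [F] concerns edges, and we need one for sites of arbitrary degree (see Section 4.1). Our bound has the same form as Demin's. We know [De] only through its description in [F], and we claim no priority for the discrete inequality. We give a complete proof of it.
- **Step 3: dynamic renormalization.** We build an unbounded component without changing $\lambda$, by the scheme of [KN], which goes back to [GM]. This is impossible for $\lambda<\lambda_c$.

**Organization of the paper.** Section 2 states one proposition for each step and derives Theorem 1.1 and Corollary 1.2. The propositions are proved in Sections 3, 4 and 5. Theorems 1.3 and 1.4 are proved in Section 6. The appendix contains the proof of the discrete gluing inequality.

## 2. Proof of Theorem 1.1

We say that property $\mathrm H(\ell,\varepsilon)$ holds if, for all $x,x'$ with $\|x-x'\|=10\ell$ and every compact connected set $\Gamma$ of diameter at least $2\ell$ that meets $\mathrm B_\ell^x$,
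$$\mathbb P_{\lambda,\mu}\big(\Gamma\leftrightarrow \mathrm B_\ell^{x'}\text{ using only balls centered in }\mathrm B^x_{15\ell}\big)\ge1-\varepsilon.$$

**Proposition 2.1.** *For every $\varepsilon>0$ there exists $\alpha=\alpha(d,\varepsilon)\in(0,1/4]$ such that the following holds. Let $\mu$ be supported in $(0,w]$, and assume that $\lambda r^{d-1}w\,\mu([2r,w])\ge1$. If*
$$\mathbb P_{\lambda,\mu}(\mathrm B_r\leftrightarrow\partial \mathrm B_n)>2(w/n)^\alpha$$
*for some $n\ge w$, then $\mathrm H(\ell,\varepsilon)$ holds for some $\ell\ge w$.*

For the second proposition, let $\mathcal X$ be a Borel set of balls with bounded centers and radii. Let $\xi$ be a finite deterministic set of balls, and let $o\in\xi$. For a set of balls $A$, write $o\to A$ if some chain in $\xi\cup(\eta\cap\mathcal X)$ starts at $o$ and ends in $A$.

**Proposition 2.2.** *Let $A,T$ be Borel sets of balls and let $h\ge0$. Assume that for every chain $\gamma$ in $\xi\cup\mathcal X$ from $o$ to $A$ with no ball in $T$,*
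$$\mathbb P_{\lambda,\mu}\big(\text{some chain in }\eta\cap\mathcal X\text{ meets a ball of }\gamma\text{ and ends in }T\big)\ge1-e^{-h}.$$
*Then*
$$h\,\mathbb P_{\lambda,\mu}(o\to A,\ o\not\to T)\le8\,\mathbb P_{\lambda,\mu}(o\to A,\ o\to T).$$

**Proposition 2.3.** *There exists $\varepsilon_0>0$ such that the following holds. If $\mu$ is supported in $(0,\ell]$ and $\mathrm H(\ell,\varepsilon_0)$ holds, then $\theta_\mu(\lambda)>0$.*

*Proof of Theorem 1.1.* Take $\alpha=\alpha(d,\varepsilon_0)$. Let $\lambda<\lambda_c$ be close enough to $\lambda_c$ that $\lambda r^{d-1}w\,\mu([2r,w])\ge1$. The balls of radius at most $w$ do not percolate. By Propositions 2.1 and 2.3, they connect $\mathrm B_r$ to $\partial\mathrm B_n$ with probability at most $2(w/n)^\alpha$. The set of larger balls meeting $\mathrm B_n$ has mass at most
$$\lambda|\mathrm B_1|\int_w^\infty(n+t)^d\,d\mu(t)\le\lambda|\mathrm B_1|\Big(\frac{2n}w\Big)^d\int_w^\infty t^d\,d\mu(t).$$
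The event $\{\mathrm B_r\leftrightarrow\partial \mathrm B_n\}$ depends on a set of balls of finite mass, so its probability is continuous in $\lambda$. We conclude by letting $\lambda\uparrow\lambda_c$. ∎

*Proof of Corollary 1.2.* Fix $r$ with $\mu([2r,\infty))>0$. Theorem 1.1 then applies for all large $w$. Taking $n=Kw$, and letting first $w$ and then $K$ go to infinity, we get $\theta_\mu(\lambda_c)=0$.

Under 1, the integral in Theorem 1.1 is $O(w^{-\delta})$. The choice $w=n^{1-\delta/(d+\delta+\alpha)}$ gives 2 with $c=\alpha\delta/(d+\delta+\alpha)$. Conversely, a ball of radius at least $n$ that covers the origin meets $\partial\mathrm B_n$. Hence
$$\mathbb P_{\lambda_c,\mu}(0\leftrightarrow\partial \mathrm B_n)\ge1-\exp\Big(-\lambda_c|\mathrm B_1|\int_n^\infty t^d\,d\mu(t)\Big), \tag{2.1}$$
and 2 implies 1 for every $\delta<c$.

Finally, raising the intensity from $\lambda_c$ to $\lambda$ adds a ball meeting $\mathrm B_n$ with probability $O((\lambda-\lambda_c)n^d)$. Thus $\theta_\mu(\lambda)\le Cn^{-c}+O((\lambda-\lambda_c)n^d)$, and we optimize over $n$. ∎

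## 3. Connecting deterministic sets at a flat scale

In this section we prove Proposition 2.1. The constants $c,C$ depend only on $d$. Let $M\ge1$ be large, and let $\alpha\le1/4$ satisfy $2^{1/\alpha}\ge12M$. Both will be fixed at the end.

### 3.1. Choice of the scale

Set $\mathcal A_t=\{\mathrm B_r\leftrightarrow\partial \mathrm B_t\}$ and $\pi(t)=\mathbb P(\mathcal A_t)$. On $[w,n]$ the function $\pi$ is nonincreasing and left-continuous, so $t^\alpha\pi(t)$ attains its maximum at some $L$. By assumption $L^\alpha\pi(L)>2w^\alpha$. Therefore $L\ge12Mw$, and
$$\pi(L)\ge(w/L)^\alpha,\qquad \pi(t)\le(L/t)^\alpha\pi(L)\quad\text{for }t\in[w,L]. \tag{3.1}$$
Set $\ell=L/12$, $s=\ell/M\ge w$ and $f=1-(12M)^{-\alpha}$. Then
$$\pi(s)-\pi(L)\le f\pi(s). \tag{3.2}$$

### 3.2. A local event that selects a direction

Let $\mathcal F$ be the $\sigma$-algebra generated by the balls meeting $\mathrm B_s$. For $8\ell\le\|y\|\le12\ell$, let $\mathcal H_y$ be the event that $\mathrm B_r\leftrightarrow \mathrm B_\ell^y$ using only balls that meet $\mathrm B_{\|y\|}$. The sphere $\partial \mathrm B_{\|y\|}$ is covered by $m=m(d)$ balls of radius $\ell$ whose centers $y_1,\dots,y_m$ lie on it. Set $\zeta=(2f)^{1/m}$ and
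$$\mathcal G_y=\mathcal A_s\cap\{\mathbb P(\mathcal H_y^c\mid\mathcal F)\le\zeta\}\in\mathcal F.$$

**Lemma 3.1.** *We have $\mathbb P(\mathcal G_y)\ge\pi(L)/(2m)$.*

*Proof.* By (3.2) and Markov's inequality, the event $\mathcal A_s\cap\{\mathbb P(\mathcal A_L^c\mid\mathcal F)\le2f\}$ has probability at least $\pi(s)/2$. Since $\mathcal A_L\subset\bigcup_k\mathcal H_{y_k}$, the Harris–FKG inequality for the balls not meeting $\mathrm B_s$ gives
$$\prod_{k=1}^m\mathbb P(\mathcal H_{y_k}^c\mid\mathcal F)\le\mathbb P(\mathcal A_L^c\mid\mathcal F).$$
Hence one of the events $\mathcal G_{y_k}$ occurs with probability at least $\pi(s)/2$. By rotation invariance, each of them has the same probability as $\mathcal G_y$. ∎

### 3.3. Second moment

*Proof of Proposition 2.1.* Let $x,x',\Gamma$ be as in $\mathrm H(\ell,\varepsilon)$, and fix $z\in\Gamma\cap \mathrm B_\ell^x$. For $1\le j\le J:=\lfloor\ell/2r\rfloor$, choose $x_j\in\Gamma$ with $\|x_j-z\|=2rj$. Then
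$$D_{ij}:=\|x_i-x_j\|\ge2r|i-j|,\qquad 8\ell\le\|x'-x_j\|\le12\ell.$$
Let $G_j$ and $H_j$ be the translates by $x_j$ of $\mathcal G_{x'-x_j}$ and $\mathcal H_{x'-x_j}$.

Let $I_j$ be the set of balls with radius in $[2r,w]$ and center at distance less than $r$ from $x_j$. Every ball of $I_j$ contains $\mathrm B_r^{x_j}$. The sets $I_j$ are disjoint and have a common mass $\nu\ge cr/w$. Define
$$Z=\sum_j\sum_{b\in\eta\cap I_j}\mathbf 1\{\eta\setminus\{b\}\in G_j\},\qquad Z'=\sum_j\sum_{b\in\eta\cap I_j}\mathbf 1\{\eta\setminus\{b\}\in G_j\setminus H_j\}.$$
If $Z>Z'$, then $\Gamma\leftrightarrow \mathrm B_\ell^{x'}$ using balls centered in $\mathrm B_{15\ell}^x$.

The Mecke formula gives $\mathbb EZ'\le\zeta\,\mathbb EZ$. Together with Lemma 3.1 and (3.1), it also gives
$$\mathbb EZ\ge cJ\nu\pi(L)\ge c(\ell/w)^{3/4}\ge cM^{3/4}. \tag{3.3}$$
Writing $db$ for the intensity measure, we have
$$\mathbb EZ^2=\mathbb EZ+\sum_{i,j}\int_{I_i}\int_{I_j}\mathbb P\big(\eta\cup\{b'\}\in G_i,\ \eta\cup\{b\}\in G_j\big)\,db'\,db.$$
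We bound the integrand according to the value of $D_{ij}$.

- If $D_{ij}>4s$, no ball meets both $\mathrm B_s^{x_i}$ and $\mathrm B_s^{x_j}$. The integrand equals $\mathbb P(G_i)\mathbb P(G_j)$.
- If $8w\le D_{ij}\le4s$, both $\mathrm B_r^{x_i}$ and $\mathrm B_r^{x_j}$ are connected to distance $D_{ij}/4$ in $\eta$. These two events are independent, so the integrand is at most $\pi(D_{ij}/4)^2$.
- If $D_{ij}<8w$, we bound the integrand by $1$.

By (3.1), in the last two cases the integrand is at most $C\big(L/\max(D_{ij},w)\big)^{1/2}\pi(L)^2$. These cases require $|i-j|\le2s/r$. Their total contribution is therefore at most
$$C\nu^2\pi(L)^2J\sum_{0\le k\le2s/r}\Big(\frac{L}{\max(rk,w)}\Big)^{1/2}\le C\nu^2\pi(L)^2J\,\frac{\sqrt{Ls}}r\le CM^{-1/2}\big(J\nu\pi(L)\big)^2.$$
With (3.3), this yields $\operatorname{Var}Z\le CM^{-1/2}(\mathbb EZ)^2$. Hence
$$\mathbb P(Z\le Z')\le\mathbb P(Z\le\tfrac12\mathbb EZ)+\mathbb P(Z'\ge\tfrac12\mathbb EZ)\le CM^{-1/2}+2\zeta.$$
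We first choose $M$ large, and then $\alpha$ small, so that the right-hand side is at most $\varepsilon$. ∎

## 4. Gluing inequality

### 4.1. Why is an inequality for edges not enough?

The proof in [F] selects a random open path in such a way that opening one more edge changes the selection probability by a factor at most two. This uses the fact that an edge merges at most two clusters. A large ball may merge arbitrarily many, and the corresponding factor is exponential in their number. Since Theorem 1.1 has to be uniform in $w$, we need an inequality for site percolation whose constant does not depend on the degrees.

### 4.2. Gluing for site percolation

Consider a finite graph with a distinguished open vertex $o$. Every other vertex $v$ is open with probability $p_v\in(0,1)$, independently. Let $A$ and $T$ be sets of vertices. We write $o\to A$ if a path of open vertices joins $o$ to $A$. For a set of vertices $S\ni o$, let $u(S)$ be the probability that there is no path from $S$ to $T$ whose vertices outside $S$ are all open. Note that $u$ is nonincreasing in $S$.

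**Proposition 4.1.** *If $u(\gamma)\le e^{-h}$ for every path $\gamma$ from $o$ to $A$, then*
$$h\,\mathrm P(o\to A,\ o\not\to T)\le8\,\mathrm P(o\to A,\ o\to T).$$

The proof is in the appendix. By continuity, the statement extends to $p_v\in[0,1]$.

### 4.3. Gluing for Boolean percolation

*Proof of Proposition 2.2.* Partition $\mathcal X$ into finitely many Borel cells of diameter at most $1/N$. We require each cell to be contained in or disjoint from $A$, and likewise for $T$. Choose a representative ball in each cell. Let $\eta_N$ be the set of representatives of the cells that contain a point of $\eta$. Then $\xi\cup\eta_N$ is a site percolation on a finite intersection graph.

Almost surely, no ball of $\eta$ is tangent to another ball of $\eta\cup\xi$. So, for $N$ large, $\xi\cup\eta_N$ and $\xi\cup(\eta\cap\mathcal X)$ have the same intersection graph. The two probabilities in Proposition 4.1 thus converge to those in Proposition 2.2.

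Let $u_N$ be the maximum of $u(\gamma)$ over the discrete paths from $o$ to $A$. It remains to show that $\limsup u_N\le e^{-h}$. We may assume that the maximizing path has no ball in $T$, since otherwise $u_N=0$. Let $\Gamma_N$ be the union of its balls. Pass to a subsequence that realizes the upper limit and along which $\Gamma_N$ converges to a compact set $\Gamma$ for the Hausdorff distance.

For $t>0$, the set $\{z:\operatorname{dist}(z,\Gamma)=t\}$ is Lebesgue-null. Hence, almost surely for $N$ large, the following three events coincide:

- $\Gamma_N$ is joined to $T$ by a chain in $\eta_N$;
- $\Gamma$ is joined to $T$ by a chain in $\eta\cap\mathcal X$;
- $\Gamma_N$ is joined to $T$ by a chain in $\eta\cap\mathcal X$.

The first has probability at most $1-u_N$, and the third has probability at least $1-e^{-h}$. The result follows. ∎

## 5. Dynamic renormalization

In this section we prove Proposition 2.3. By scaling, we may take $\ell=1$. Fix $\sigma>0$ such that $1-7\sigma$ exceeds the critical parameter of site percolation on $\mathbb Z^2$. Fix an integer $K$ with $(1-\sigma/2)^K\le\sigma$. Finally, choose $\varepsilon_0$ so that $\kappa:=32/\log(1/\varepsilon_0)$ satisfies $K\kappa\le\sigma/2$.

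### 5.1. One step

Identify $\mathbb Z^2$ with $\mathbb Z^2\times\{0\}^{d-2}$. For a finite set $U\subset\mathbb Z^2$, let $\eta_U$ be the set of balls of $\eta$ centered in $\bigcup_{y\in U}(40y+[-20,20)^d)$. Let $o=\mathrm B_1$. Let $E(U,y)$ be the event that a chain in $\{o\}\cup\eta_U$ joins $o$ to a ball meeting $\mathrm B_1^{40y}$.

**Lemma 5.1.** *Let $U'\subset U$, and let $y,y'\in U\setminus U'$ be neighbors. Then*
$$\mathbb P\big(E(U,y)\setminus E(U,y')\mid\eta_{U'}\big)\le\kappa.$$

*Proof.* Cut the segment from $40y$ to $40y'$ into four segments $[x,x']$ of length $10$. For each of them, $\mathrm B_{15}^x$ lies in the union of the cubes of $y$ and $y'$. We apply Proposition 2.2 with $\xi=\{o\}\cup\eta_{U'}$, and with $\mathcal X$ the set of balls of radius at most $1$ centered in the cubes of $U\setminus U'$. For $A$ and $T$ we take the sets of balls meeting $\mathrm B_1^x$ and $\mathrm B_1^{x'}$, respectively.

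The union of a chain from $o$ to $A$ is connected, has diameter at least $2$ and meets $\mathrm B_1^x$. By $\mathrm H(1,\varepsilon_0)$, we may take $h=\log(1/\varepsilon_0)$. Summing the four bounds $8/h$ gives the result. ∎

### 5.2. Dynamic exploration

*Proof of Proposition 2.3.* We test the sites of $K\mathbb Z^2$ one at a time, revealing cubes as we go. For neighbors $v_0,v$ in $K\mathbb Z^2$, let $[v_0,v]$ be the segment of $\mathbb Z^2$ joining them. Suppose that $U$ is the set of revealed sites. An untested site $v$ is *ready from $v_0$* if
$$\mathbb P\big(E(U\cup[v_0,v],v)\mid\eta_U\big)\ge1-\sigma.$$
Initially $U=\emptyset$, and the origin is ready with the convention $[v_0,0]=\{0\}$.

To test a site $v$ that is ready from $v_0$, we reveal $[v_0,v]$ and set $U_0=U\cup[v_0,v]$. Then we treat separately each untested neighbor $v'$ of $v$ in $K\mathbb Z^2$. Write $[v,v']=\{y_0=v,y_1,\dots,y_K=v'\}$ and set
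$$U_i=U_0\cup\{y_1,\dots,y_i\},\qquad E_i=E(U_i,y_i),\qquad M_i=\mathbb P(E_K\mid\eta_{U_i}).$$
We reveal $y_1,y_2,\dots,y_{K-1}$ in order, stopping at the first $i\in\{0,\dots,K-1\}$ such that $M_i\ge1-\sigma$. The test *succeeds* if $E_0$ occurs and such an index exists for every $v'$.

A site of $K\mathbb Z^2$ is revealed only when it is tested. The interior of $[v,v']$ is revealed only during the tests of $v$ and $v'$. This has two consequences. First, none of $y_0,\dots,y_K$ belongs to $U$. Second, after a successful test, each $v'$ remains ready from $v$ until it is tested. Indeed, later revelations do not change the conditional probability of $E_K$, and $E(\cdot,v')$ is increasing in its first argument. We can therefore continue as long as some successful site has an untested neighbor.

Let us bound the probability of failure given $\eta_U$. The event $E_0$ fails with probability at most $\sigma$. Fix $v'$. By Lemma 5.1, the probability that $E_0$ occurs and some $E_i$ fails is at most $K\kappa\le\sigma/2$. By the same lemma, $\mathbb P(E_{i+1}\setminus E_K\mid\eta_{U_i})\le K\kappa$. Hence
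$$\mathbb P(E_{i+1}\mid\eta_{U_i})\le1-\sigma/2\qquad\text{on }\{M_i<1-\sigma\}.$$
By successive conditioning, the probability that $E_1,\dots,E_K$ all occur while $M_0,\dots,M_{K-1}$ are all smaller than $1-\sigma$ is at most $(1-\sigma/2)^K\le\sigma$.

Thus, whatever the past, a test fails with probability at most $\sigma+4(\sigma/2+\sigma)=7\sigma$. The set of successful sites therefore dominates the cluster of the origin in a supercritical site percolation on $\mathbb Z^2$ (see [GM, Lemma 1]). With positive probability it is infinite, and then $\mathrm B_1$ meets an unbounded component. Hence $\theta_\mu(\lambda)>0$. ∎

## 6. Critical exponents: proofs of Theorems 1.3 and 1.4

With $\alpha$ as in Theorem 1.1, set
$$a=\frac{\alpha}{9d},\qquad\beta=\frac a4,\qquad\delta_0=\frac\beta{20}.$$
Fix $\delta\le\delta_0$ and write $\mathbb P=\mathbb P_{\lambda_c,\mu_\delta}$. From now on, the constants $c,C$ may depend on $d$ and $\delta$. We write $n_*=n^{1/(1+3\delta)}$, so that $n_*\ge n^{1-3\delta}$.

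### 6.1. The one-arm probability

Call a ball $\mathrm B_t^z$ *close* to $x$ if $\|z-x\|\le3t$. Let $\rho(x)$ be the largest radius of a ball of $\eta$ close to $x$, with $\rho(x)=1$ if there is none. Set $\rho=\rho(0)$, so that $\mathbb P(\rho\ge t)\le Ct^{-\delta}$. Let $\eta^\circ$ be the set of balls of $\eta$ that are not close to the origin. It is independent of $\rho$.

**Lemma 6.1.** *For $1\le r\le n$, we have*
$$\mathbb P(\mathrm B_r\leftrightarrow\partial \mathrm B_n\mid\rho)\le C\big(\max(r,\rho)/n_*\big)^a, \tag{6.1}$$
$$\mathbb P(\mathrm B_r\leftrightarrow\partial \mathrm B_n)\le C(r/n_*)^a+Cn_*^{-\delta}. \tag{6.2}$$

*Proof.* Apply Theorem 1.1 with outer radius $r^{1+2\delta}$ and $w=r^{1+2\delta-\delta/(2d)}$. Its hypothesis holds for large $r$, because $r^{d-1}w\,\mu_\delta([2r,w])\ge cw\,r^{-1-\delta}$. We obtain, for $r$ larger than some $r_0$,
$$\mathbb P(\mathrm B_r\leftrightarrow\partial \mathrm B_{r^{1+2\delta}})\le2r^{-\alpha\delta/(2d)}+Cr^{-\delta/2}\le r^{-3a\delta}.$$
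We may assume that $r_0^\delta\ge2$.

Let $r_0\le r\le n$. Set $s_0=r$ and $s_{k+1}=s_k^{1+3\delta}$. The norms of two points in a ball of $\eta^\circ$ differ by a factor less than $2$. So no such ball meets two of the annuli $\{s_k\le\|z\|\le s_k^{1+2\delta}\}$, and these annuli are crossed independently in $\eta^\circ$. The $k$-th one is crossed with probability at most $(s_k/s_{k+1})^a$. Let $k$ be such that $s_k\le n<s_{k+1}$. Then $s_k\ge n_*$, and
$$\mathbb P(\mathrm B_r\leftrightarrow\partial \mathrm B_n\text{ in }\eta^\circ)\le(r/s_k)^a\le(r/n_*)^a.$$
Up to a constant, this extends to all $r\ge1$.

All the balls close to the origin lie in $\mathrm B_{4\rho}$. Applying the last bound with $\max(r,4\rho)$ in place of $r$ gives (6.1). Since $\delta<a$, we have $\mathbb E\min(1,(\rho/n_*)^a)\le Cn_*^{-\delta}$, and (6.2) follows. ∎

### 6.2. The two-point function

*Proof of Theorem 1.3.* The one-arm bounds follow from (2.1) and from (6.2) with $r=1$.

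Let $R=\|x\|$ be large. The set of balls covering both $0$ and $x$ has mass $\lambda_c\,c_{d,\delta}R^{-\delta}$. It therefore suffices to show that the probability that $0\leftrightarrow x$ while $\eta$ contains no such ball is $o(R^{-\delta})$.

Let $\mathcal L$ be the set of balls meeting both $\mathrm B_{R/3}$ and $\mathrm B_{R/3}^x$. These balls have radius at least $R/6$, and $\mathcal L$ has mass $O(R^{-\delta})$. We distinguish four cases.

- *No ball of $\eta$ is in $\mathcal L$.* Then $0$ and $x$ are both connected to distance $R/3$ in $\eta\setminus\mathcal L$. These two events are independent, so the probability is at most $CR^{-2\delta/(1+3\delta)}$.
- *At least two balls of $\eta$ are in $\mathcal L$.* This has probability $O(R^{-2\delta})$.
- *The boundary of a ball of $\eta\cap\mathcal L$ passes within distance $\sqrt R$ of $0$ or $x$.* This has probability at most $C\sqrt R\int_{R/6}^\infty t^{-2-\delta}dt=O(R^{-\delta-1/2})$.
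- *Exactly one ball of $\eta$ is in $\mathcal L$, and it is at distance more than $\sqrt R$ from $0$ or from $x$.* Then that point is connected to distance $\sqrt R$ in $\eta\setminus\mathcal L$. By independence, the probability is at most $CR^{-\delta}\,\mathbb P(0\leftrightarrow\partial \mathrm B_{\sqrt R})$.

All four bounds are $o(R^{-\delta})$. ∎

### 6.3. Regular scales

Let $q(t,R)$ be the probability that a chain of $\eta$ joins $\mathrm B_t$ to a ball of $\eta$ of radius at least $R$. Covering $\mathrm B_{2t}$ by $m=m(d)$ balls of radius $t$, we get
$$q(2t,R)\le m\,q(t,R). \tag{6.3}$$

**Lemma 6.2.** *For $t<R<N$, we have $q(t,N)\ge\frac19\,q(t,R)\,q(R,N)$.*

*Proof.* We apply Proposition 2.2 with $\xi=\{o\}$ and $o=\mathrm B_t$. Let $T$ be the set of balls of radius at least $N$, and let $A$ be a bounded set of balls of radius at least $R$. The last ball of a chain from $o$ to $A$ contains a translate of $\mathrm B_R$. So any $h<q(R,N)$ is admissible once $\mathcal X$ is large enough. This gives
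$$q(t,N)\ge\frac h{8+h}\,\mathbb P(o\to A)\ge\frac h9\,\mathbb P(o\to A).$$
We conclude by letting $\mathcal X$, $A$ and $h$ increase, in this order. ∎

Call a power of two $R$ *regular* if $q(t,R)\le9(t/R)^\beta$ for every power of two $t\in[R^{1-10\delta},R)$.

**Lemma 6.3.** *For large $N$, at least a proportion $c(d)>0$ of the powers of two in $[N^{1-20\delta},N]$ are regular.*

*Proof.* Assume first that $N$ is an irregular power of two. We define a decreasing sequence of powers of two starting at $N$. From an irregular $R$, we move to some $t\in[R^{1-10\delta},R)$ with $q(t,R)>9(t/R)^\beta$. From a regular $R$, we move to $R/2$. We stop at the first term $t'\le N^{1-10\delta}$. For $N$ large, we have $t'\ge N^{1-20\delta}$.

Let $g$ be the number of regular terms before $t'$. By Lemma 6.2 and (6.3),
$$q(t',N)\ge m^{-g}(t'/N)^\beta\ge m^{-g}N^{-5a\delta}.$$
On the other hand, a ball of radius at least $N$ contains a point of norm at least $N$. So (6.2) gives
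$$q(t',N)\le\mathbb P(\mathrm B_{t'}\leftrightarrow\partial \mathrm B_N)\le CN^{-7a\delta}.$$
For $N$ large, the interval $(N^{1-10\delta},N)$ thus contains at least $g\ge a\delta\log N/\log m$ regular scales.

Now let $N$ be arbitrary. If all the powers of two in $[N^{1-10\delta},N]$ are regular, we are done. Otherwise, we apply the previous bound to an irregular one. ∎

### 6.4. The volume at a regular scale

*Proof of Theorem 1.4.* The lower bound follows by covering the origin with a ball of radius at least $R$. By Lemma 6.3, it suffices to prove the upper bound for large regular $R$.

Let $t_0$ be the smallest power of two with $t_0\ge R^{1-10\delta}$. Below, $t$ ranges over the powers of two in $[t_0,R)$. Let $D_t$ be the set of points within distance $6t$ of the center of a ball of $\eta$ with radius in $[t,2t)$. Let
$$D_0=\{x:\rho(x)<t_0\text{ or }\rho(x)\ge R\}.$$
The set $D_0$ and the sets $D_t$ cover $\mathbb R^d$. By (6.1) and the inequality $10\delta\le7a$,
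$$\mathbb P(0\in D_0,\ 0\leftrightarrow\partial \mathrm B_R)\le Ct_0^{a-\delta}R^{-a(1-3\delta)}+CR^{-\delta}\le CR^{-\delta}. \tag{6.4}$$

**Components containing a large ball.** The balls that can witness $0\in D_t$ are contained in $\mathrm B_{8t}$, and they form a set of mass $Ct^{-\delta}$. By (6.3) and regularity, $q(8t,R)\le C(t/R)^\beta$. The Mecke formula and (6.4) then give
$$\mathbb P(\mathscr C\text{ contains a ball of }\eta\text{ of radius}\ge R)\le CR^{-\delta}+C\sum_tt^{-\delta}(t/R)^\beta\le CR^{-\delta}. \tag{6.5}$$

**Other components.** Call a component *heavy* if its volume is at least $|\mathrm B_R|$ and it contains no ball of $\eta$ of radius at least $R$. Set $\kappa_0=1/2$ and $\kappa_t=c(t/R)^{\beta/10}$, where $c$ is chosen so that $\sum_t\kappa_t\le1/2$. For $i$ equal to $0$ or to one of the values of $t$, set
$$F_i=\{\mathscr C\text{ is heavy},\ |\mathscr C\cap D_i|\ge\kappa_i|\mathscr C|\}.$$
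If $\mathscr C$ is heavy, then some $F_i$ occurs. All components are bounded by Corollary 1.2, so the mass transport principle gives
$$\mathbb P(F_i,\ 0\in D_i)=\mathbb E\Big[\mathbf 1_{F_i}\frac{|\mathscr C\cap D_i|}{|\mathscr C|}\Big]\ge\kappa_i\,\mathbb P(F_i). \tag{6.6}$$
In particular, (6.4) yields $\mathbb P(F_0)\le CR^{-\delta}$.

Fix $t$. Let $K$ be the union of $\mathrm B_{8t}$ and of the balls joined to it by a chain of balls of $\eta$ of radius less than $R$. Let $Y$ be the number of balls of $\eta$ with radius in $[t,2t)$ and center in $K+\mathrm B_{6t}$. Set
$$X=t^{-d}|K+\mathrm B_{6t}|,\qquad k=\kappa_t(R/6t)^d.$$
On $F_t$, at least $k$ balls with radius in $[t,2t)$ are centered within distance $6t$ of $\mathscr C$. Applying the Mecke formula to a ball witnessing $0\in D_t$, we get
$$\mathbb P(F_t,\ 0\in D_t)\le Ct^{-\delta}\,\mathbb P(Y\ge k-1). \tag{6.7}$$

We claim that $\mathbb P(Y\ge k-1)\le C\kappa_t^2$. This is trivial unless $t/R$ is small, so we may assume that $k\ge2$ and $6t\le R$. Set $X_0=\kappa_t^3\,t^\delta(R/t)^d$.

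Adding a ball of radius in $[t,2t)$ can only increase $X$. It changes $K$ only if it meets $K$, and in that case its center already lies in $K+\mathrm B_{6t}$. The Mecke formula therefore gives $\mathbb E[Y\mathbf 1_{X\le X_0}]\le Ct^{-\delta}X_0$. By Markov's inequality,
$$\mathbb P(Y\ge k/2,\ X\le X_0)\le C\kappa_t^2.$$

The balls of radius at least $R$ are independent of $K$. On $\{X>X_0\}$, those that meet $K$ form a set of mass at least $cR^{-d-\delta}t^dX_0=c\kappa_t^3(t/R)^\delta$. Hence
$$\mathbb P(X>X_0)\le C\kappa_t^{-3}(t/R)^{-\delta}q(8t,R)\le C(t/R)^{7\beta/10-\delta}\le C\kappa_t^2.$$
This proves the claim.

Combining the claim with (6.6) and (6.7), and using $\delta\le\beta/20$, we obtain
$$\sum_t\mathbb P(F_t)\le C\sum_tt^{-\delta}(t/R)^{\beta/10}\le CR^{-\delta}.$$
Together with (6.5) and the bound on $\mathbb P(F_0)$, this concludes the proof. ∎

## Appendix A. The gluing inequality for site percolation

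We prove Proposition 4.1. Let $\mathcal C$ be the open cluster of $o$, and let $\mathcal C_v$ be this cluster when $v$ is forced to be closed. A vertex $v\ne o$ is *pivotal* if $\mathcal C$ meets $T$ and $\mathcal C_v$ does not.

Add to the graph an open vertex $\mathfrak t$ adjacent to the vertices of $T$. It is not used to define clusters. Every open self-avoiding path from $o$ to $\mathfrak t$ visits the pivotal vertices in the same order $v_1,\dots,v_n$. Setting $C_i=\mathcal C_{v_i}$, we have $C_i\cup\{v_i\}\subset C_{i+1}$.

The first lemma produces many configurations with a pivotal vertex out of configurations where $o\not\to T$. The second bounds the number of times each of them is counted.

**Lemma A.1.** *Let $S\ni o$ be disjoint from $T$. Let $W\ge0$ be a function on sets of vertices such that $W(C)=0$ unless $S\subset C$. Then*
$$\tfrac12\log\frac1{u(S)}\ \mathrm E\big[W(\mathcal C)\mathbf 1_{o\not\to T}\big]\le\mathrm E\Big[\max_{1\le i\le n}W(C_i)\Big],$$
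*where the maximum is $0$ if there is no pivotal vertex.*

*Proof.* We explore the configuration from $\mathfrak t$, ignoring some open vertices at random.

**The exploration.** A state consists of a set $R\ni\mathfrak t$ of retained vertices and a set $D$ of discarded vertices. Let $u(R,D)$ be the probability that, in an independent configuration, no path from $S$ to $R$ has all its intermediate vertices open and outside $D$. We start from $(\{\mathfrak t\},\emptyset)$, where $u(R,D)=u(S)$. No neighbor of $S$ will be retained, so $u(R,D)$ stays positive.

At each step, examine the first unexamined neighbor $v$ of $R$. Set $p=p_v$ and
$$x=x_v=1-\frac{u(R\cup\{v\},D)}{u(R,D\cup\{v\})}\in[0,1].$$
We have $x=1$ if and only if $v$ is a neighbor of $S$. With $\psi(y)=-\log(1-y)$, define
$$k=\frac{\psi(px)}{p\,\psi(x)}\in[0,1],$$
with $k=1$ if $x=0$ and $k=0$ if $x=1$. If $v$ is closed, discard it. If $v$ is open, retain it with probability $k$. Otherwise discard it and call it *pruned*. The exploration ends when $R$ has no unexamined neighbor, and then $u(R,D)=1$.

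We will use the inequality
$$p(1-k)\ge\tfrac12(1-p)\,\psi(px). \tag{A.1}$$
It is trivial for $x=0$. For $x>0$, set $g(y)=y/\psi(y)=\int_0^1(1-y)^s\,ds$. Then $g'\le-1/2$, and so
$$\frac{p(1-k)}{\psi(px)}=\frac{g(px)-g(x)}x\ge\frac{1-p}2.$$

**Conditioning on the cluster.** Set $H=-\log u(R,D)$. Conditioning on the state of $v$ in the independent configuration gives $u(R,D)=(1-px)\,u(R,D\cup\{v\})$. Thus $H$ changes by $-\psi(px)$ if $v$ is discarded, and by $\psi(x)-\psi(px)$ if $v$ is retained.

Fix a possible value $C\supset S$ of $\mathcal C$ that is disjoint from $T$, and let $\partial C$ be its outer vertex boundary. Given $\mathcal C=C$, the vertices of $\partial C$ are closed, so the exploration never examines a vertex of $C$. The vertices outside $C\cup\partial C$ keep their independent laws and are not neighbors of $S$. For such a vertex, the mean increment of $H$ is $pk\psi(x)-\psi(px)=0$. Since $H$ goes from $\log(1/u(S))$ to $0$, we obtain
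$$\log\frac1{u(S)}\ \mathrm P(\mathcal C=C)=\sum_{v\in\partial C}\mathrm E\big[\psi(p_vx_v)\mathbf 1\{\mathcal C=C,\ v\text{ is examined}\}\big].$$

For $v\in\partial C$, we have $\{\mathcal C=C\}=\{\mathcal C_v=C\}\cap\{v\text{ is closed}\}$. The event $\{\mathcal C_v=C,\ v\text{ is examined}\}$ and the value of $x_v$ do not depend on the state of $v$. By (A.1),
$$\tfrac12\log\frac1{u(S)}\ \mathrm P(\mathcal C=C)\le\sum_{v\in\partial C}\mathrm P(\mathcal C_v=C,\ v\text{ is pruned}). \tag{A.2}$$

**Conclusion.** On the event in the right-hand side, $v$ is open, adjacent to $C$, and joined to $\mathfrak t$ by an open path. Hence $v$ is pivotal. Moreover, at most one pivotal vertex is pruned. Indeed, every open path from $\mathfrak t$ to $v_i$ passes through $v_n,\dots,v_{i+1}$, so $v_i$ is examined only if all of these are retained. Multiplying (A.2) by $W(C)$ and summing over $C$ proves the lemma. ∎

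We now choose the weights. Let $C\ni o$ be connected. Say that $y$ *dominates* $y'$ if every path from $o$ to $y'$ in $C$ contains $y$. This is the ancestor relation of a tree on $C$ rooted at $o$.

If $C$ meets $A$, descend this tree from $o$ as follows. Stop at the first vertex of $A$. Until then, move to a uniformly chosen child among those whose subtree meets $A$. Let $w_C$ be the law of the final vertex, and set $w_C=0$ if $C\cap A=\emptyset$. Let $S(z,C)$ be the union of the self-avoiding paths from $o$ to $z$ in $C$. Define
$$W_{z,S}(C)=w_C(z)\,\mathbf 1\{S=S(z,C)\}.$$

**Lemma A.2.** *In every configuration, $\sum_{z,S}\max_{1\le i\le n}W_{z,S}(C_i)\le4$.*

*Proof.* Set $C_0=\emptyset$, $v_0=o$ and $\Delta_i=C_i\setminus C_{i-1}$. The only vertex of $\mathcal C\setminus C_i$ adjacent to $C_i$ is $v_i$. So a self-avoiding path in $\mathcal C$ between two vertices of $C_i\cup\{v_i\}$ stays in this set. It follows that the trees of the sets $C_j$, $j>i$, all agree on $C_i\cup\{v_i\}$. In each of them, the subtree of $v_i$ is $C_j\setminus C_i$.

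Let $z\in A\cap\Delta_i$ and $j>i$. Then $S(z,C_j)$ does not depend on $j$. The weight $w_{C_j}(z)$ depends only on whether $C_j\setminus C_i$ meets $A$, and it is nonincreasing in $j$. Therefore
$$\sum_S\max_jW_{z,S}(C_j)\le w_{C_i}(z)+w_{C_{i+1}}(z),$$
where the last term is omitted if $i=n$.

In the tree of $C_i$ or of $C_{i+1}$, a descent ending in $\Delta_i$ passes through $v_1,\dots,v_{i-1}$. For $j<i$, the set $\Delta_j$ is the subtree of $v_{j-1}$ with the subtree of $v_j$ removed. If $\Delta_j$ meets $A$, a descent from $v_{j-1}$ reaches $v_j$ with probability at most $1/2$.

The total contribution of $A\cap\Delta_i$ is thus at most $2\cdot2^{-N_i}$, where $N_i$ is the number of $j<i$ such that $\Delta_j$ meets $A$. The numbers $N_i$ are distinct as $i$ ranges over the indices for which $\Delta_i$ meets $A$. Summing over these indices gives the bound $4$. ∎

*Proof of Proposition 4.1.* We have $\sum_{z,S}W_{z,S}(\mathcal C)=\mathbf 1_{o\to A}$. Every set $S$ that carries some weight contains a path from $o$ to $A$, so it satisfies $u(S)\le e^{-h}$. Apply Lemma A.1 to each $W_{z,S}$ with $S\cap T=\emptyset$, and sum. This gives
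$$\frac h2\,\mathrm P(o\to A,\ o\not\to T)\le\mathrm E\Big[\sum_{z,S}\max_{1\le i\le n}W_{z,S}(C_i)\Big].$$
The sum inside the expectation vanishes unless $o\to A$ and $o\to T$, and it is at most $4$ by Lemma A.2. ∎

## References

[ATT] D. Ahlberg, V. Tassion, A. Teixeira. Sharpness of the phase transition for continuum percolation in $\mathbb R^2$. *Probab. Theory Related Fields* 172 (2018).

[BR] A. Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502.

[De] Demin. Preprint posted on Zenodo, 13 December 2026, as described in [F].

[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion. Subcritical phase of $d$-dimensional Poisson–Boolean percolation and its vacant set. *Ann. H. Lebesgue* 3 (2020).

[DT] B. Dembin, V. Tassion. Almost sharp sharpness for Poisson Boolean percolation. arXiv:2209.00999.

[F] Y. Feng. Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher. arXiv:2612.24674.

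[G] J.-B. Gouéré. Subcritical regimes in the Poisson Boolean model of continuum percolation. *Ann. Probab.* 36 (2008).

[GM] G. Grimmett, J. Marstrand. The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London Ser. A* 430 (1990).

[GT] J.-B. Gouéré, M. Théret. Equivalence of some subcritical properties in continuum percolation. *Bernoulli* 25 (2019).

[KN] G. Kozma, S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

[Le] J. Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on $\mathbb Z^d$ in all dimensions $d\ge2$. Lean 4 formalization, 2026.

[LP] G. Last, M. Penrose. *Lectures on the Poisson Process*. Cambridge University Press, 2017.

[O] OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, 2026.
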